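\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mq}{\mathcal{M}_q}

\begin{document}

\title{Bases and linear extension for Sobolev spaces on arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every non-empty open set $\Omega\subset\R^n$ and $1<p<\infty$, we prove that $W^{1,p}_0(\Omega)$ is isomorphic to $L^p(0,1)$, hence has an unconditional basis. The main step is that $W^{1,p}_0(\Omega)$ is complemented in $W^{1,p}(\R^n)$. Equivalently, traces on an arbitrary closed set admit a bounded linear extension operator, even when $p\le n$. This step only requires doubling and a Poincar\'e inequality.

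\medskip
{\bf MSC numbers 2020:} 46E35, 46B15, 31C45
\end{abstract}

\tableofcontents

\section*{Introduction}

Fix $1<p<\infty$. If $\Omega\subset\R^n$ is open, write $W_0^{1,p}(\Omega)$ for the closure of $C_0^\infty(\Omega)$ in $W^{1,p}(\R^n)$, the norm being given by
$$
\|f\|_{1,p}^p=\|f\|_p^p+\|\nabla f\|_p^p .
$$
We use real scalars; the complex case follows by complexification.

This is the space in which the Dirichlet problem is posed when nothing is known about $\partial\Omega$. A basic question about it is whether it has a Schauder basis and, more precisely, whether it is isomorphic to $L^p$. Bases have been constructed under assumptions on the boundary, see \cite{FJN}, \cite{CF}, \cite{Tr} and the survey \cite{PW}. We shall remove all such assumptions by proving the following property:
$$
\mbox{there is a bounded linear projection from $W^{1,p}(\R^n)$ onto $W_0^{1,p}(\Omega)$.}\eqno(C_p)
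$$

Property $(C_p)$ is a form of Whitney's extension problem. Set $S=\R^n\setminus\Omega$. The trace $f|_S$ of a Sobolev function is the restriction of its quasicontinuous representative, modulo sets of zero capacity. By the theorem of Havin and Bagby, $f|_S=0$ exactly when $f\in W_0^{1,p}(\Omega)$ (\cite{AH}, Theorem 9.1.3). Thus the trace space $W^{1,p}(\R^n)|_S$ is the quotient of $W^{1,p}(\R^n)$ by $W^{1,p}_0(\Omega)$, and $(C_p)$ says that there is a bounded linear operator
$$
E:W^{1,p}(\R^n)|_S\to W^{1,p}(\R^n)\quad\mbox{with}\quad (Eg)|_S=g .
$$

For $p=2$ one has the orthogonal projection. When Sobolev functions are continuous, the problem was solved by Shvartsman.

\begin{theo}[\cite{Sh}]\label{shv}
If $p>n$, a bounded linear extension operator exists for every closed set $S\subset\R^n$.
\end{theo}

Fefferman, Israel and Luli \cite{FIL} obtained the analogous result for Sobolev spaces of higher order, again for $p>n$.

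When $p\le n$, points have zero capacity and the size of $S$ may vary arbitrarily with position and scale. Extension operators were constructed for Ahlfors regular sets of dimension $d>n-p$ \cite{JW}, then for sets whose $d$-dimensional Hausdorff content is uniformly large at all their points and all small scales \cite{Ry}, \cite{VT}. The closest result that we know of is due to Tyulenev \cite{Ty}. For compact sets of positive $d$-dimensional content, $d>n-p$, he constructs linear extension operators from $W^{1,p}(\R^n)|_S$ into $W^{1,p-\ep}(\R^n)$. To our knowledge, both $(C_p)$ and the existence of a basis have remained open for general sets when $p\le n$ and $p\ne2$.

Our argument uses little of the Euclidean structure. Let $M$ be a connected, complete, non-compact Riemannian manifold. Let $\mu$ be the Riemannian measure or, more generally, a measure whose density in local charts is a Muckenhoupt $A_p$ weight. Define $W^{1,p}(M)$ as the completion of $C_0^\infty(M)$ for the norm above, computed with $\mu$, and $W_0^{1,p}(\Omega)$ as before. If $B$ is a ball, $r(B)$ is its radius, $\lambda B$ is the concentric ball of radius $\lambda r(B)$, and $f_B$ is the $\mu$-average of $f$ on $B$. We assume that, for all balls $B$ and all smooth $f$,
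$$
\mu(2B)\le C\mu(B),\eqno(D)
$$
$$
\int_B|f-f_B|^p\,d\mu\le C\,r(B)^p\int_B|\nabla f|^p\,d\mu.\eqno(P_p)
$$

Here is the main result.

\begin{theo}\label{main}
Let $1<p<\infty$ and let $(M,\mu)$ satisfy $(D)$ and $(P_p)$. For every open set $\Omega\subset M$, there is a linear projection $P$ from $W^{1,p}(M)$ onto $W_0^{1,p}(\Omega)$ whose norm is bounded in terms of $p$ and the constants in $(D)$ and $(P_p)$ only. Moreover, $f-Pf\ge0$ whenever $f\ge0$.
\end{theo}

The function $f-Pf$ depends only on the trace of $f$, and has that same trace. Taking it as the extension, we get

\begin{cor}\label{ext}
Let $1<p<\infty$. For every closed set $S\subset\R^n$, there is a positivity preserving linear extension operator from $W^{1,p}(\R^n)|_S$ into $W^{1,p}(\R^n)$, of norm at most $C(n,p)$.
\end{cor}

The question on bases is answered by the next statement.

\begin{theo}\label{basis}
Let $1<p<\infty$. For every non-empty open set $\Omega\subset\R^n$, the space $W_0^{1,p}(\Omega)$ is isomorphic to $L^p(0,1)$, with constants depending only on $n$ and $p$. It has an unconditional basis made of functions in $C_0^\infty(\Omega)$.
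\end{theo}

Since weights are allowed in Theorem \ref{main}, we can also treat the fractional spaces $W^{s,p}=B^s_{p,p}$.

\begin{cor}\label{frac}
Let $0<s<1<p<\infty$. For every non-empty open set $\Omega\subset\R^n$, the closure of $C_0^\infty(\Omega)$ in $W^{s,p}(\R^n)$ is complemented, and is isomorphic to $\ell^p$.
\end{cor}

Let us indicate the limits of these results.
\begin{enumerate}
\item Corollary \ref{ext} is false for $p=1$, already for a hyperplane in dimension $n\ge2$, by a theorem of Peetre \cite{Pe}.
\item The projection depends on $p$, and its construction involves the Hahn--Banach theorem. We give no closed formula for the trace norm.
\item The proof uses truncation, and does not cover spaces of order greater than one.
\end{enumerate}

The starting point is a splitting of Whitney type,
$$
f\,\one_\Omega=\sum_\alpha(f-f_{B_\alpha})\psi_\alpha+\sum_\alpha f_{B_\alpha}\psi_\alpha ,
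$$
as in the Calder\'on--Zygmund decomposition of Sobolev functions of \cite{Au} and \cite{AC}. With the Whitney partition of unity of $\Omega$, the first sum is controlled by $(P_p)$. To estimate the second one term by term, one would need Hardy's inequality with the distance to the boundary, which fails for general $\Omega$. In Section \ref{secpart} we build another partition of unity, from the level sets of a sequence of $p$-torsion functions, for which both sums are under control. The Hardy inequality that goes with it is proved by testing a supersolution, as in \cite{An}, and by an absorption argument with small exponents in the manner of Wannebo \cite{Wa}.

It then remains to extend the map $f\mapsto(f_{B_\alpha})$, with values in a weighted $\ell^p$ space, from $W^{1,p}_0(\Omega)$ to $W^{1,p}(M)$. This is possible because $W^{1,p}_0(\Omega)$ is a lattice. The lemma we use is a variant of the extension theorem for regular operators of L\'evy and Pisier (see \cite{Pi}). It is applied in Section \ref{secproj} and proved in Section \ref{seclem}.

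\section{A partition of unity adapted to an open set}\label{secpart}

Throughout, $(D)$ and $(P_p)$ are in force, integrals are taken with respect to $\mu$, and $C$ depends only on $p$ and on the constants in $(D)$ and $(P_p)$. We abbreviate $W=W^{1,p}(M)$ and $W_0=W_0^{1,p}(\Omega)$. In this section, $\Omega$ is relatively compact with smooth boundary. This assumption is purely qualitative: $C$ never depends on $\Omega$.

\begin{pro}\label{partition}
There is a countable family of balls $B_\alpha$, of functions $\psi_\alpha\in W$ with compact support in $\Omega$, and of non-zero functions $H_\alpha\in L^p$, with $\psi_\alpha,H_\alpha\ge0$, such that
\begin{equation}\label{p1}
\sum_\alpha\psi_\alpha=\one_\Omega,\qquad \sum_\alpha\one_{\{\psi_\alpha>0\}}\le C,\qquad \psi_\alpha+|\nabla\psi_\alpha|\le CH_\alpha,
\end{equation}
\begin{equation}\label{p2}
\sum_\alpha\int H_\alpha^p|f|^p\le C\|f\|_{1,p}^p\quad\mbox{for all }f\in W_0,
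\end{equation}
\begin{equation}\label{p3}
\sum_\alpha\int H_\alpha^p|f-f_{B_\alpha}|^p\le C\|\nabla f\|_p^p\quad\mbox{for all }f\in W.
\end{equation}
\end{pro}

We first collect some known facts. Next we define the torsion functions and arrange them in a sequence. Finally we prove (\ref{p2}) and (\ref{p3}).

\subsection{Known facts}

We use the standard calculus in $W$ (see \cite{HKM}, Chapter 1). In particular, $\nabla f=0$ almost everywhere on each level set of $f$, both $W$ and $W_0$ are lattices, and if $f\in W$ satisfies $0\le f\le g$ for some $g\in W_0$, then $f\in W_0$.

By the theorem of Keith and Zhong \cite{KZ}, $(D)$ and $(P_p)$ imply $(P_q)$ for some $q\in[1,p)$, with controlled constants. In $\R^n$ one simply takes $q=1$. Let $\mathcal M$ be the uncentered maximal operator and set $\Mq F=(\mathcal M|F|^q)^{1/q}$. Then $\Mq$ is bounded on $L^p$. The usual telescoping argument \cite{HaK} gives, for continuous $h\in W$,
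\begin{equation}\label{point}
|h(x)-h_B|\le C\,r(B)\,\Mq(\nabla h)(x),\qquad x\in 2B.
\end{equation}
If $h$ vanishes on a set $A\subset B$ of positive measure, then $\mu(A)|h_B|\le\int_B|h-h_B|$. Hence
\begin{equation}\label{point0}
|h(x)|\le C\,\frac{\mu(B)}{\mu(A)}\,r(B)\,\Mq(\nabla h)(x),\qquad x\in B.
\end{equation}

Let $\Delta_p$ be the $p$-Laplacian of $(M,\mu)$, so that $-\Delta_pv$ acts on a test function $\phi$ by $\int|\nabla v|^{p-2}\nabla v\cdot\nabla\phi$. Let $v\ge0$ be a Sobolev function on a ball $B$, let $a\ge0$ be a constant, and put $k=(a\,r(B)^p)^{1/(p-1)}$. There are constants $C_0\ge1$ and $\sigma>0$, with the same dependence as $C$, such that
\begin{align}
-\Delta_pv\le a\ \mbox{ in }B&\ \Longrightarrow\ \mathop{\rm ess\,sup}_{\frac12B}v\le C_0\big((v^p)_B\big)^{1/p}+C_0k,\label{mean}\\
-\Delta_pv\ge -a\ \mbox{ in }B&\ \Longrightarrow\ \big((v^\sigma)_{\frac12B}\big)^{1/\sigma}\le C_0\mathop{\rm ess\,inf}_{\frac12B}v+C_0k.\label{harn}
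\end{align}
These are the local boundedness and weak Harnack inequalities \cite{Se}, \cite{Tru}. They come from Moser's iteration applied to $v+k$, which needs only doubling and the Sobolev--Poincar\'e inequality implied by $(D)$ and $(P_p)$ (see \cite{HKM}, Chapter 3, and \cite{HaK}).

\subsection{Torsion functions}

Call a \emph{scale} any $\frac14$-Lipschitz function $r:M\to(0,1]$. Its \emph{torsion function} $u$ is the minimizer in $W_0$ of
\begin{equation}\label{energy}
\int_\Omega|\nabla u|^p+r^{-p}|1-u|^p .
\end{equation}
Truncation shows that $0\le u\le1$, and we have
\begin{equation}\label{EL}
\int|\nabla u|^{p-2}\nabla u\cdot\nabla\phi=\int r^{-p}(1-u)^{p-1}\phi,\qquad\phi\in W_0.
\end{equation}
If $0\le\phi\in C_0^\infty(M)$, testing with $\phi\min(1,u/\ep)$ and letting $\ep\to0$ gives
\begin{equation}\label{sub}
-\Delta_pu\le r^{-p}\quad\mbox{on all of }M.
\end{equation}
The right-hand side of (\ref{EL}) is bounded, and $M\setminus\Omega$ has positive lower density at each boundary point. By the usual consequences of (\ref{harn}), $u$ is therefore continuous on $M$, positive in $\Omega$, and zero elsewhere.

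Denote by $\mathcal D$ the set of continuous functions in $W$ with compact support in $\Omega$.

\begin{lem}\label{test}
For $g\in\mathcal D$,
\begin{equation}\label{hardy0}
\int_{\{u<1/4\}}(|\nabla u|^p+r^{-p})|g|^p\le C\int_{\{u<1/2\}}|\nabla g|^p.
\end{equation}
For bounded $g\in W$ and $t>0$,
\begin{equation}\label{cacc}
\int_{\{u>t\}}|\nabla u|^p|g|^p\le C\int_{\{u>t\}}|\nabla g|^p+r^{-p}|g|^p.
\end{equation}
\end{lem}

\paragraph{Proof:} The choice $\phi=(\frac12-u)_+|g|^p$ in (\ref{EL}) gives
$$
\int_{\{u<1/2\}}\Big(|\nabla u|^p+\frac{(1-u)^{p-1}(\frac12-u)}{r^p}\Big)|g|^p\le\frac p2\int_{\{u<1/2\}}(|\nabla u||g|)^{p-1}|\nabla g|.
$$
The choice $\phi=(u-t)_+|g|^p$ gives
$$
\int_{\{u>t\}}|\nabla u|^p|g|^p\le\int_{\{u>t\}}p\,(|\nabla u||g|)^{p-1}|\nabla g|+r^{-p}|g|^p.
$$
In both cases we conclude by Young's inequality.

\subsection{Passing to a finer scale}

From now on, set
$$
\delta=\frac1{128\,C_0},\qquad\theta(t)=\min(1,(2-t)_+).
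$$

\begin{lem}\label{step}
Let $r$ be a scale with torsion function $u$. There is a scale $r'\le r/4$, with torsion function $u'$, such that:
\begin{enumerate}
\item $u'\ge\min(2u,\frac12)$;
\item if $u(x)<2\delta$, then $u<\frac18$ on $B(x,2r'(x))$;
\item for all $g\in\mathcal D$,
$$
\int_{\{u<2\delta\}}(r')^{-p}|g|^p\le C\int_{\{u<1/2\}}|\nabla g|^p.
$$
\end{enumerate}
\end{lem}

\paragraph{Proof:} Let $F=\{u\ge\frac18\}$, a compact subset of $\Omega$. Let $d$ be the distance to $F$, with $d=\infty$ if $F$ is empty. By continuity, $d\ge d_0>0$ on $\{u\le\frac1{16}\}$. For $0<\eta\le d_0$, define the scale
$$
r'=\min\Big(\frac r4,\frac{d+\eta}8\Big).
$$
If $u(x)<2\delta$, then $r'(x)\le d(x)/4$, which proves 2.

We show that 1 holds for small $\eta$. The function $\min(1,16u)\in W_0$ differs from $1$ only where $d\ge d_0$. Using it as a competitor, we see that the minimum of (\ref{energy}) for $r'$ stays bounded as $\eta\to0$. Since $r'\le\eta$ on $F$, it follows that $\int_F(1-u')^p\to0$. Now $-\Delta_p(1-u')\le0$ in $\Omega$, and the compact set $\{u\ge\frac14\}$ lies in the interior of $F$. By (\ref{mean}), $u'\to1$ uniformly on that set. Fix $\eta$ so small that $u'\ge\frac12$ there.

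Let $\phi=(\min(2u,\frac12)-u')_+\in W_0$. On $\{\phi>0\}$ we have $u'<\frac12$, hence $u<\frac14$ and $\nabla\phi=2\nabla u-\nabla u'$. The equations for $u$ and $u'$ give
\begin{align*}
\int_{\{\phi>0\}}&\big(|2\nabla u|^{p-2}2\nabla u-|\nabla u'|^{p-2}\nabla u'\big)\cdot(2\nabla u-\nabla u')\\
&=\int\Big(\frac{2^{p-1}(1-u)^{p-1}}{r^p}-\frac{(1-u')^{p-1}}{(r')^p}\Big)\phi
\ \le\ \int\frac{2^{p-1}-2^{p+1}}{r^p}\,\phi\ \le\ 0.
\end{align*}
By strict monotonicity, $\nabla\phi=0$. Thus $\phi=0$, which is 1.

To prove 3, fix $c\in(0,1]$ with $C_0(2c)^{p/(p-1)}\le\frac1{16}$. On the part of $\{u<2\delta\}$ where $d\ge cr$, we have $r'\ge cr/8$, and (\ref{hardy0}) applies.

Consider next a point $x$ with $u(x)<2\delta$ and $\rho:=d(x)<cr(x)$. Then $r'(x)\ge\rho/8$. Pick $y\in F$ at distance $\rho$ from $x$, and let $B=B(y,\rho)\subset B(x,2\rho)$. On $B$ we have $r\ge r(x)/2$, so that (\ref{sub}) and (\ref{mean}) yield
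$$
\tfrac18\le u(y)\le C_0\big((u^p)_B\big)^{1/p}+\tfrac1{16}.
$$
Hence $(u^p)_B\ge(8\delta)^p\ge2(4\delta)^p$. As $u\le1$, the set $A=B\cap\{u\ge4\delta\}$ satisfies
$$
\mu(A)\ge(4\delta)^p\mu(B)\ge C^{-1}\mu(B(x,2\rho)).
$$
The function $h=g\,\theta\big(u/(2\delta)\big)$, which does not depend on $x$, vanishes on $A$ and equals $g$ at $x$. By (\ref{point0}) on $B(x,2\rho)$,
$$
\frac{|g(x)|}{r'(x)}\le C\,\Mq(\nabla h)(x).
$$
The integral of $(r')^{-p}|g|^p$ over all such $x$ is therefore at most
$$
C\|\nabla h\|_p^p\le C\int_{\{u<4\delta\}}|\nabla g|^p+|\nabla u|^p|g|^p,
$$
and another application of (\ref{hardy0}) ends the proof.

\subsection{A Hardy inequality}

Start from $r_0=1$ and put $r_{j+1}=r_j'$. Let $u_j$ be the torsion function of $r_j$, and let $u_{-1}=0$. By Lemma \ref{step},
\begin{equation}\label{grow}
u_{j+k}\ge\min(2^ku_j,\tfrac12),\qquad j\ge-1,\ k\ge0.
\end{equation}
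Fix an integer $m\ge1$ with $2^m\delta\ge\frac12$.

Set $U_j=\theta(u_j/\delta)$, so that $U_{-1}=1$. By (\ref{grow}), $U_j>0$ implies $U_{j-1}=1$. Thus, for $j\ge0$, the function $\chi_j=U_{j-1}-U_j$ is non-negative, and
$$
E_j:=\{\chi_j>0\}=\{u_{j-1}<2\delta,\ u_j>\delta\}
$$
is open and relatively compact in $\Omega$. Since $u_0>0$ in $\Omega$, (\ref{grow}) also shows that $U_j$ vanishes on a given compact subset of $\Omega$ for all large $j$. Hence $\sum_{j\ge0}\chi_j=\one_\Omega$, and the sum is locally finite in $\Omega$. Define
$$
G_j=|\nabla\chi_j|+r_j^{-1}\one_{E_j},\qquad G=\Big(\sum_{j\ge0}G_j^p\Big)^{1/p}.
$$
Note that $G_j=0$ almost everywhere outside $E_j$, and that
\begin{equation}\label{gradchi}
|\nabla\chi_j|\le\delta^{-1}\sum_{i=j-1}^{j}|\nabla u_i|\,\one_{\{\delta<u_i<2\delta\}}.
\end{equation}

\begin{lem}\label{hardy}
For all $f\in W_0$, one has $\int G^p|f|^p\le C\|f\|_{1,p}^p$.
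\end{lem}

\paragraph{Proof:} Let $g\in\mathcal D$. We have $\{u_j<\frac12\}\subset\{u_{j-1}<\frac12\}$. So (\ref{gradchi}), (\ref{hardy0}) and assertion 3 of Lemma \ref{step} give
\begin{equation}\label{onelevel}
\int G_0^p|g|^p\le C\|g\|_{1,p}^p,\qquad \int G_j^p|g|^p\le C\int_{\{u_{j-1}<1/2\}}|\nabla g|^p\quad(j\ge1).
\end{equation}
The sets on the right are nested, and we shall sum with a weight.

On $\Omega$, let $N=\sum_{j\ge0}U_j$, a locally finite sum. It has three properties. First, $N\le j+1$ on $E_j$, because $U_i=0$ there for $i>j$. Secondly, $N\ge j-m$ on $\Omega\cap\{u_{j-1}<\frac12\}$, because (\ref{grow}) forces $u_i<\delta$ there for $i\le j-1-m$. Thirdly, $|\nabla N|\le G$. Indeed, $\nabla U_j$ is carried by the open set $\{\delta<u_j<2\delta\}$, these sets are pairwise disjoint, and $\nabla U_j=-\nabla\chi_j$ on the $j$th one.

Let $0<\ep\le1$. The first two properties and (\ref{onelevel}) imply
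\begin{align*}
\int_\Omega G^p|g|^pe^{\ep N}&\le\sum_{j\ge0}e^{\ep(j+1)}\int G_j^p|g|^p\\
&\le C\int_\Omega|g|^p+C\int_\Omega|\nabla g|^p\sum_{0\le j\le N+m}e^{\ep j}\\
&\le\frac C\ep\int_\Omega(|g|^p+|\nabla g|^p)\,e^{\ep N}.
\end{align*}
Take $g=fe^{-\ep N/p}$ with $f\in C_0^\infty(\Omega)$. By the third property,
$$
\int G^p|f|^p\le\frac C\ep\|f\|_{1,p}^p+C\ep^{p-1}\int G^p|f|^p.
$$
The last integral is finite, since only finitely many $E_j$ meet the support of $f$. As $p>1$, it can be absorbed for small $\ep$. Fatou's lemma extends the inequality to $W_0$.

\subsection{Localisation on balls}

We now prove Proposition \ref{partition}. Fix $j\ge0$. Vitali's covering lemma provides a finite family $\mathcal B_j$ of balls $B=B(x,r_j(x))$, $x\in E_j$, such that the balls $\frac1{10}B$ are disjoint and the balls $\frac12B$ cover $E_j$. On $2B$ we have $\frac12r(B)\le r_j\le\frac32r(B)$. By $(D)$, the balls $2B$, $B\in\mathcal B_j$, thus have overlap at most $C$. Choose Lipschitz functions $0\le\varphi_B\le\one_B$ with $|\nabla\varphi_B|\le C/r(B)$ and $\sum_{B\in\mathcal B_j}\varphi_B=1$ on $E_j$.

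For $\alpha=(j,B)$ with $B\in\mathcal B_j$, set
$$
B_\alpha=B,\qquad\psi_\alpha=\chi_j\varphi_B,\qquad H_\alpha=G_j\one_B.
$$
Then $H_\alpha$ is non-zero, because $B\cap E_j$ is a non-empty open set. Each point belongs to at most two of the sets $E_j$, and $r_j\le1$, so (\ref{p1}) holds. Since $\sum_\alpha H_\alpha^p\le CG^p$, Lemma \ref{hardy} gives (\ref{p2}).

It is enough to prove (\ref{p3}) for $f\in C_0^\infty(M)$. Consider the sets
$$
Z_j=\{u_{j-1}<\tfrac18,\ u_j>\delta\}\supset E_j.
$$
If $x\in Z_j$, then $u_i(x)\ge\frac12$ for all $i\ge j+m$. Hence $\sum_j\one_{Z_j}\le m+1$.

Fix $\alpha=(j,B)$. We have $2B\subset\{u_{j-1}<\frac18\}$, by assertion 2 of Lemma \ref{step} if $j\ge1$ and trivially if $j=0$. Let $\zeta$ be a Lipschitz function with $\one_B\le\zeta\le\one_{2B}$ and $|\nabla\zeta|\le C/r(B)$, and put $g=\zeta(f-f_B)$. By (\ref{point}),
$$
|\nabla g|+r_j^{-1}|g|\le C\,\one_{2B}\,\Mq(\nabla f).
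$$
Apply (\ref{cacc}) with $t=\delta$ to $u_j$ and, if $j\ge1$, to $u_{j-1}$. Using (\ref{gradchi}), the inequality $r_{j-1}\ge r_j$ and the inclusion $\{u_{j-1}>\delta\}\subset\{u_j>\delta\}$, we get
$$
\int H_\alpha^p|f-f_B|^p\le\int G_j^p|g|^p\le C\int_{2B\cap Z_j}\Mq(\nabla f)^p.
$$
Summing over $B\in\mathcal B_j$ and then over $j$, we obtain (\ref{p3}) from the $L^p$ boundedness of $\Mq$.

\section{The projection and its consequences}\label{secproj}

The second ingredient is the following extension lemma, in which $\Omega$ is any open set.

\begin{lem}\label{lattice}
Let $(\Lambda_\alpha)$ be a countable family of positive continuous linear forms on $W$ such that
$$
\sum_\alpha|\Lambda_\alpha f|^p\le\|f\|_{1,p}^p\quad\mbox{for all }f\in W_0.
$$
Then there are linear forms $\lambda_\alpha$ on $W$ such that $\lambda_\alpha=\Lambda_\alpha$ on $W_0$, $\lambda_\alpha f\le\Lambda_\alpha f$ whenever $f\ge0$, and
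$$
\sum_\alpha|\lambda_\alpha f|^p\le\|f\|_{1,p}^p\quad\mbox{for all }f\in W.
$$
\end{lem}

\subsection{From the partition of unity to the projection}

We prove Theorem \ref{main}. Suppose first that $\Omega$ is relatively compact with smooth boundary. With the notation of Proposition \ref{partition}, let $\kappa_\alpha=\int H_\alpha^p>0$. By (\ref{p2}) and (\ref{p3}),
$$
\sum_\alpha\kappa_\alpha|f_{B_\alpha}|^p\le C_1\|f\|_{1,p}^p,\qquad f\in W_0,
$$
with $C_1$ independent of $\Omega$. Apply Lemma \ref{lattice} to $\Lambda_\alpha f=(\kappa_\alpha/C_1)^{1/p}f_{B_\alpha}$, and set
$$
a_\alpha(f)=f_{B_\alpha}-(C_1/\kappa_\alpha)^{1/p}\lambda_\alpha f.
$$
The forms $a_\alpha$ are positive, they vanish on $W_0$, and
\begin{equation}\label{coeff}
\sum_\alpha\kappa_\alpha|f_{B_\alpha}-a_\alpha(f)|^p\le C_1\|f\|_{1,p}^p,\qquad f\in W.
\end{equation}
For $f\in C_0^\infty(M)$, define
$$
Pf=\sum_\alpha b_\alpha,\qquad b_\alpha=(f-a_\alpha(f))\psi_\alpha.
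$$
Each $b_\alpha$ has compact support in $\Omega$, hence belongs to $W_0$. By (\ref{p1}),
$$
\|b_\alpha\|_{1,p}^p\le C\int\psi_\alpha|\nabla f|^p+C\int H_\alpha^p|f-f_{B_\alpha}|^p+C\kappa_\alpha|f_{B_\alpha}-a_\alpha(f)|^p.
$$
Thus $\sum_\alpha\|b_\alpha\|_{1,p}^p\le C\|f\|_{1,p}^p$, by (\ref{p3}) and (\ref{coeff}). Both $b_\alpha$ and $\nabla b_\alpha$ vanish almost everywhere outside $\{\psi_\alpha>0\}$, and these sets have bounded overlap. So the series converges in $W_0$, and $P$ extends to an operator from $W$ to $W_0$ of norm at most $C$.

If $f\in C_0^\infty(\Omega)$, then all $a_\alpha(f)$ vanish and $Pf=f$. Hence $P$ is a projection onto $W_0$. Finally, the formula
$$
f-Pf=f\,\one_{M\setminus\Omega}+\sum_\alpha a_\alpha(f)\psi_\alpha,
$$
in which the sum is finite at each point, extends to all $f\in W$ by density. It shows that $I-P$ preserves positivity.

Now let $\Omega$ be arbitrary. Write it as an increasing union of relatively compact open sets $\Omega_k$ with smooth boundary, and let $P_k$ be the corresponding projections. They are uniformly bounded, and $W$ is separable and reflexive. So a subsequence converges in the weak operator topology to an operator $P$, with the same bound. The space $W_0^{1,p}(\Omega)$ and the cone of non-negative functions are weakly closed. Hence $P$ takes its values in $W_0^{1,p}(\Omega)$, and $I-P$ preserves positivity. If $f\in C_0^\infty(\Omega)$, then $P_kf=f$ for large $k$, so that $Pf=f$. Theorem \ref{main} follows.

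\subsection{From the projection to bases}

We prove Theorem \ref{basis}. We use Pe\l czy\'nski's decomposition theorem \cite{Pel}: if each of two Banach spaces $X$ and $Y$ is isomorphic to a complemented subspace of the other, and $Y$ is isomorphic to $\ell^p(Y)$, then $X$ is isomorphic to $Y$. The constants in the conclusion depend only on those in the hypotheses. Take $X=W_0^{1,p}(\Omega)$ and $Y=L^p(0,1)$.

The operator $(1-\Delta)^{1/2}$ is an isomorphism from $W^{1,p}(\R^n)$ onto $L^p(\R^n)$, which is isometric to $Y$. By Theorem \ref{main}, $X$ is thus isomorphic to a complemented subspace of $Y$.

Conversely, let $Q\subset\Omega$ be an open cube of side at most $1$. By Theorem \ref{main} again, $W_0^{1,p}(Q)$ is complemented in $X$. Its norm is equivalent to $\|\nabla f\|_p$, uniformly in $Q$, so by scaling we may take $Q=(0,1)^n$. Odd reflection identifies $W_0^{1,p}(Q)$ with the space of functions in $W^{1,p}((\R/2\mathbb Z)^n)$ that are odd in each variable. On this torus, $(1-\Delta)^{1/2}$ is an isomorphism from $W^{1,p}$ onto $L^p$ which commutes with the reflections. Hence $W_0^{1,p}(Q)$ is isomorphic to $L^p(Q)$, that is, to $Y$.

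Therefore $X$ is isomorphic to $Y$, with constants depending only on $n$ and $p$. The Haar system yields an unconditional basis of $X$. A sufficiently small perturbation of a basis is an equivalent basis, so its elements may be taken in the dense subspace $C_0^\infty(\Omega)$.

\subsection{From weights to fractional spaces}

We prove Corollary \ref{frac}. On $M=\R^n\times\R$, let $d\mu=|y|^{p(1-s)-1}dx\,dy$. The exponent lies in $(-1,p-1)$, so the density is an $A_p$ weight, and $(D)$ and $(P_p)$ hold (\cite{HKM}, Chapter 15).

By the weighted trace theorem (see \cite{MR}), restriction to $y=0$ defines a bounded operator $R:W^{1,p}(M)\to W^{s,p}(\R^n)$, which has the bounded right inverse
$$
Tf(x,y)=\zeta(y)\int_{\R^n}f(x-yz)\rho(z)\,dz.
$$
Here $\rho\in C_0^\infty(\R^n)$ has integral $1$, and $\zeta\in C_0^\infty(\R)$ satisfies $\zeta(0)=1$.

Let $\widehat\Omega=M\setminus\big((\R^n\setminus\Omega)\times\{0\}\big)$. Then $T$ maps $C_0^\infty(\Omega)$ into $C_0^\infty(\widehat\Omega)$, and $R$ maps $C_0^\infty(\widehat\Omega)$ into $C_0^\infty(\Omega)$. If $P$ is the projection given by Theorem \ref{main} for $\widehat\Omega$, it follows that $RPT$ is a bounded projection from $W^{s,p}(\R^n)$ onto the closure of $C_0^\infty(\Omega)$.

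Finally, wavelet expansions show that $W^{s,p}(\R^n)$ is isomorphic to $\ell^p$ \cite{Tr}, and every infinite-dimensional complemented subspace of $\ell^p$ is isomorphic to $\ell^p$ \cite{Pel}.

\section{Proof of Lemma \ref{lattice}}\label{seclem}

Write $e(f)=|f|^p+|\nabla f|^p$. We first share out this energy among the forms $\Lambda_\alpha$. Each form can then be extended separately.

\begin{lem}\label{weights}
Under the hypotheses of Lemma \ref{lattice}, there are measurable functions $w_\alpha\ge0$ with $\sum_\alpha w_\alpha\le1$ such that, for all $\alpha$ and all $f\in W_0$,
$$
|\Lambda_\alpha f|^p\le\int e(f)\,w_\alpha.
$$
\end{lem}

\paragraph{Proof:} Let $K$ be the set of families $w=(w_\alpha)$ in $L^\infty$ with $w_\alpha\ge0$ and $\sum_\alpha w_\alpha\le1$. It is convex, and compact for the product of the weak$^*$ topologies. To each finite family of functions $f_{\alpha k}\in C_0^\infty(\Omega)$, associate the continuous affine function on $K$ given by
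$$
\Phi(w)=\sum_{\alpha,k}\Big(\int e(f_{\alpha k})\,w_\alpha-|\Lambda_\alpha f_{\alpha k}|^p\Big).
$$
These functions form a convex cone.

We claim that each $\Phi$ is non-negative at some point of $K$. Put
$$
F_\alpha=\Big(\sum_k|f_{\alpha k}|^p\Big)^{1/p},\qquad F=\max_\alpha F_\alpha.
$$
These are Lipschitz functions with compact support in $\Omega$. The triangle inequality in $\ell^p$ gives $e(F_\alpha)\le\sum_ke(f_{\alpha k})$ almost everywhere. For $(c_k)$ in the unit ball of the dual of $\ell^p$, we have $\sum_kc_kf_{\alpha k}\le F$. Since $\Lambda_\alpha$ is positive, it follows that
$$
\sum_k|\Lambda_\alpha f_{\alpha k}|^p\le(\Lambda_\alpha F)^p.
$$
Partition $M$ into finitely many measurable sets $A_\alpha\subset\{F=F_\alpha\}$. Then $e(F)=e(F_\alpha)$ almost everywhere on $A_\alpha$. The hypothesis, applied to $F$, yields
$$
\sum_{\alpha,k}|\Lambda_\alpha f_{\alpha k}|^p\le\sum_\alpha(\Lambda_\alpha F)^p\le\int e(F)\le\sum_{\alpha,k}\int_{A_\alpha}e(f_{\alpha k}).
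$$
This proves the claim, with $w_\alpha=\one_{A_\alpha}$.

Suppose that no point of $K$ makes all the functions $\Phi$ non-negative. By compactness, the same is true for finitely many of them, say $\Phi_1,\dots,\Phi_l$. The compact convex set $(\Phi_1,\dots,\Phi_l)(K)$ is then disjoint from $[0,\infty)^l$. Separating these two sets, we find a combination of the $\Phi_i$ with non-negative coefficients which is negative on all of $K$. This contradicts the claim.

So there is $w\in K$ for which the desired inequalities hold on $C_0^\infty(\Omega)$. They extend to $W_0$ by density, and Lemma \ref{weights} is proved.

\bigskip

We turn to Lemma \ref{lattice}. Fix $\alpha$, and consider on $W$ the seminorm $\nu(f)=(\int e(f)w_\alpha)^{1/p}$ and the set
$$
\Gamma=\{g\in W;\ g_+\in W_0\}.
$$
Since $(g+h)_+\le g_++h_+$, this set is a convex cone. It contains $W_0$ and all non-positive functions in $W$. For $g\in\Gamma$, positivity and Lemma \ref{weights} give
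$$
\Lambda_\alpha g\le\Lambda_\alpha g_+\le\nu(g_+)\le\nu(g).
$$
Consequently,
$$
\pi(f)=\inf_{g\in\Gamma}\big(\nu(f+g)-\Lambda_\alpha g\big)
$$
defines a sublinear functional on $W$, with $-\nu\le\pi\le\nu$ and $\pi(-g)\le-\Lambda_\alpha g$ for $g\in\Gamma$.

By the Hahn--Banach theorem, there is a linear form $\lambda_\alpha\le\pi$. It satisfies $|\lambda_\alpha|\le\nu$ on $W$ and $\lambda_\alpha\ge\Lambda_\alpha$ on $\Gamma$. The latter inequality shows that $\lambda_\alpha=\Lambda_\alpha$ on $W_0$, and that $\lambda_\alpha f\le\Lambda_\alpha f$ for $f\ge0$. The former gives
$$
\sum_\alpha|\lambda_\alpha f|^p\le\int e(f)\sum_\alpha w_\alpha\le\|f\|_{1,p}^p
$$
for all $f\in W$, which completes the proof.

\end{document}
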